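# Instanton Floer homology in every rank: eigenvalues, sutures and SU(N) representations

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $N\ge2$ we prove an analogue of Muñoz's eigenvalue theorem for the $U(N)$ instanton homology of $S^1\times\Sigma_g$. We deduce that $U(N)$ sutured instanton homology is well defined, and is non-zero for taut sutured manifolds. This answers a question of Daemi and Xie on $SU(N)$ representations of knot groups for all $N$. It also determines which $PU(N)$-bundles on closed oriented 3-manifolds carry flat connections.

## 1. Introduction

Fix $N\geq 2$, and put $n=N-1$ and $\zeta=e^{2\pi i/N}$. Let $Y$ be a closed, connected, oriented 3-manifold and $\gamma\subset Y$ a 1-cycle. The pair $(Y,\gamma)$ is *admissible* if $\gamma\cdot S$ is coprime to $N$ for some closed oriented surface $S$. Higher-rank instanton homology of admissible pairs was constructed by Kronheimer and Mrowka [KM2]. Duncan [Du] developed it for $PU(N)$ as one side of the quilted Atiyah–Floer conjecture. We write $I(Y,\gamma)$ for the version with complex coefficients and determinant-one gauge group.

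These constructions leave open when the groups are non-zero and what they detect. Our answers have the following consequences.

**Theorem A.** *Let $K$ be a non-trivial knot in an integral homology sphere $Y$. For every $N\ge2$ there is a homomorphism $\pi_1(Y\setminus K)\to SU(N)$ with non-abelian image that sends a meridian to $c\cdot\mathrm{diag}(1,\zeta,\dots,\zeta^{N-1})$. Here $c=1$ for odd $N$ and $c=e^{\pi i/N}$ for even $N$.*

**Theorem B.** *A $PU(N)$-bundle over a closed oriented 3-manifold admits a flat connection if and only if it is trivial on every embedded 2-sphere.*

To state the Floer-theoretic results, recall the operators $\mu_r(a)$ on $I(Y,\gamma)$, for $2\le r\le N$ and $a\in H_*(Y)$. They have degree $2r-\dim a$. We normalize them by multiplying $\mu_r(a)$ by $\rho^{2r-\dim a}$, where $\rho$ is a root of unity depending only on $N$, fixed in §4. Put $\beta_r=\mu_r(\mathrm{pt})$ and, for $S\in H_2(Y)$,
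$$P(x)=x^N+\sum_{r=2}^N(-1)^r\beta_rx^{N-r},\qquad A_S(x)=\sum_{r=2}^N(-1)^r\mu_r(S)x^{N-r}.$$
Write $x=w+w^{-1}$, $\omega_j=e^{\pi ij/N}$ and $x_j=\omega_j+\omega_j^{-1}$. We use the Chebyshev polynomials
$$P_0(x)=w^N+w^{-N},\qquad U(x)=P_0'(x)/N=\prod_{j=1}^n(x-x_j).$$
Define operators $k(S)=(k_1(S),\dots,k_n(S))$ by the invertible linear change of variables
$$\frac{A_S(x)}{U(x)}=\sum_{j=1}^n\frac{(\omega_j^{-1}-\omega_j)\,k_j(S)}{x-x_j}.\tag{1}$$

Let $I^\circ(Y,\gamma)$ be the generalized eigenspace of the $\beta_r$ on which $P=P_0$. For a connected surface $R$ of genus $g\geq 1$, let $I(Y,\gamma|R)\subset I^\circ(Y,\gamma)$ be the generalized eigenspace on which every $k_j(R)$ equals $g-1$. Finally, put
$$\square_h=\{k\in\mathbb Z^n:|k_j|\le h\text{ for all }j\}.$$

**Theorem C.** *Let $g\ge1$, $h=g-1$, and let $d$ be coprime to $N$. The joint spectrum of $k(\Sigma_g)$ on $I^\circ(S^1\times\Sigma_g,\ d\cdot S^1\times \mathrm{pt})$ is exactly $\square_h$. The generalized eigenspace at each vertex $(\pm h,\dots,\pm h)$ is one-dimensional.*

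**Theorem D.**

1. *On $I^\circ(Y,\gamma)$, the eigenvalues of $k_j(S)$ are integers, bounded in absolute value by half the Thurston norm of $S$.*
2. *Let $(Y,R)$ be a closure of a balanced sutured manifold $M$, with $\gamma\cdot R\equiv1 \pmod N$. Then $\dim I(Y,\gamma|R)$ depends only on $M$ and the restriction of the bundle to $M$. It is non-zero if $M$ is taut.*
3. *Let $Y$ be irreducible, and let $R\subset Y$ be a connected surface with $\gamma\cdot R$ coprime to $N$. Then $I(Y,\gamma|R)\ne0$ if and only if $R$ minimizes the Thurston norm in its class.*

### Previous results

For $N=2$, Theorem C is due to Muñoz [Mu], and Theorems A, B and D are due to Kronheimer and Mrowka [KM1]. Daemi and Xie [DX] posed Theorem A as a question and constructed a sutured theory for $N=3$. Daemi, Iida and Scaduto [DIS] proved Theorems A–C and sutured non-vanishing for $N=3$, using Earl's presentation of the cohomology of the rank three moduli space. They left $N\ge4$ open.

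Thus Theorem A was known when $2$ or $3$ divides $N$. It was also known for infinitely many $N$, depending on $K$, when the Alexander polynomial of $K$ is non-trivial (see [DX, §1.1]).

### Method

We use no presentation of a cohomology ring. Hecke modifications give the quantum corrections to the Mumford relations at instanton numbers below one, where there is no bubbling (§3). In genus one and two this already gives exact relations (§4). Comparing different fibrations of one 3-manifold then produces every eigenvalue in $\square_h$ (§5). An interpolation lemma (§6) shows that these eigenvalues force the remaining corrections to vanish (§7). Sections 8 and 9 adapt the topological arguments of [KM1].

Deforming classical relations is Muñoz's strategy; see also [XZ, DIS]. The role of $P_0$ is suggested by the physics of the Seiberg–Witten curve [DS, MM], but no physical input is used. We do not determine the eigenvalues at arbitrary values of $P$.

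## 2. The Floer package

We use the following properties, which hold for all $N$; see [KM2], [DX, §§2–3] and [DIS, §2].

**(F1)** $I(Y,\gamma)$ is finite-dimensional and relatively $\mathbb Z/4N$-graded, and it depends only on $[\gamma]$ modulo $N$. If the projectively flat connections with fixed determinant dual to $\gamma$ are all non-degenerate, their number bounds its dimension. The operators $\mu_r(a)$ graded-commute. We call multiplication of the degree $m$ part by $e^{2\pi im/4N}$ the *grading symmetry*.

**(F2)** Homology-oriented cobordisms with 2-cycles and $\mu$-insertions induce maps satisfying the gluing law. Gluing along a non-separating hypersurface gives a supertrace, up to a universal non-zero factor. Adding a surface $S\subset Y$ to the product 2-cycle in $[0,1]\times Y$ defines an even operator $\varepsilon_S$ commuting with the $\mu_r(a)$.

**(F3)** $V_{g,d}=I(S^1\times\Sigma_g,\ d\cdot S^1\times\mathrm{pt})$ is a Frobenius superalgebra. Its unit is the invariant of $D^2\times\Sigma_g$, and its trace $\langle\cdot\rangle$ is computed on $S^2\times\Sigma_g$ with a long neck. It is generated by
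$$\alpha_r=\mu_r(\Sigma_g),\qquad\beta_r,\qquad\psi_r(\eta)=\mu_r(\eta)\ \ (\eta\in H_1(\Sigma_g)),\qquad\varepsilon=\varepsilon_{\Sigma_g},$$
with $\varepsilon^N=1$. Its dimension is $N\dim H^*(\mathcal N_{g,d})$, where $\mathcal N_{g,d}$ is the moduli space of stable rank $N$ bundles with fixed determinant of degree $d$.

Let $\mathbb A_g$ be the free graded-commutative algebra on the $\alpha,\beta,\psi$. It surjects onto $H^*(\mathcal N_{g,d})$ [AB]. We omit $d$ when $d=1$. *Weight* means half the degree, so $\alpha_r$ has weight $r-1$.

Mapping classes preserve the relations of $V_g$. By Zariski density, $Sp(2g,\mathbb C)$ acts on $V_g$, fixing $\alpha_r,\beta_r,\varepsilon$. Fix a symplectic basis $a_i,b_i$ of $H_1(\Sigma_g)$. The first factor of the maximal torus defines a grading, which we call *charge*. The class $\psi_r(a_1)$ has charge $1$, the class $\psi_r(b_1)$ has charge $-1$, and the other generators have charge $0$.

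The gluing law also gives:

**(F4)** Let $S\subset(0,1)\times Y$ be a connected embedded surface of genus $g$ with $\gamma\cdot S\equiv d$. Then the relations of $V_{g,d}$ hold for the corresponding operators on $I(Y,\gamma)$.

The next lemma is the excision argument of [KM1, §7].

**Lemma 2.1.** *Suppose the generalized eigenspace of $V^\circ_{g,d}$ at $k=(g-1,\dots,g-1)$ is one-dimensional. For $i=1,2$, let $R_i\subset Y_i$ be connected of genus $g$, with $\gamma_i\cdot R_i=d$. Cut along the $R_i$ and reglue crosswise to obtain $(Y,\gamma,R)$. Then the saddle cobordism induces an isomorphism*
$$I(Y_1,\gamma_1|R_1)\otimes I(Y_2,\gamma_2|R_2)\cong I(Y,\gamma|R).$$
*Moreover, $\dim I(Y,\gamma|R)=1$ whenever $Y$ fibres with fibre $R$ of genus $g$ and $\gamma\cdot R=d$.*

*Proof.* Compose the saddle cobordism with its reverse, in either order. The composite contains a copy of $S^1\times\Sigma_g$. Cutting there and capping with two copies of $D^2\times\Sigma_g$ gives the product cobordism.

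Projecting to the stated eigenspaces at the ends inserts, on this neck, the projector onto the one-dimensional summand of $V_{g,d}$. That projector is $e\otimes e/\langle e\rangle$, where $e$ is the projection of the unit. So both composites are non-zero multiples of the identity.

For the last assertion, glue a mapping torus to its inverse to obtain $S^1\times\Sigma_g$. ∎

The isomorphism intertwines the operators of classes that are homologous in the cobordism.

## 3. Relations below the bubbling threshold

Let $\Sigma$ be a curve of genus $g=h+1\geq 1$. On $X=\mathbb P^1\times\Sigma$, put $F=[\mathrm{pt}\times\Sigma]$ and $H=[\mathbb P^1\times\mathrm{pt}]$. Consider torsion-free sheaves $E$ of rank $N$ whose restriction to the generic fibre $\mathrm{pt}\times\Sigma$ is stable of degree one. Put
$$e(E)=\tfrac12c_1(E)^2-N\,\mathrm{ch}_2(E),$$
which is $N$ times the instanton number.

For fixed Chern classes and the polarization $H+tF$ with $t\gg0$, generic fibre stability is equivalent both to slope stability and to slope semistability [HL, §5.3]. Bogomolov's inequality gives $e(E)\ge0$.

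Let $M_e$ be the fine projective moduli space of these sheaves with determinant $\mathcal O(H+eF)$ and $\mathrm{ch}_2=0$. Then $M_0=\mathcal N_g$, and $M_e$ has virtual dimension $\dim\mathcal N_g+2e$. Passing to the double dual lowers $e$ by $N$ times the colength. Hence for $e<N$ all sheaves in $M_e$ are locally free.

**Lemma 3.1.** *There is a choice of sign $q=\pm\varepsilon^{-1}$ such that, up to an overall sign,*
$$\langle q^{-e}z\rangle=\int_{[M_e]^{\rm vir}}z$$
*for $0\le e<N$ and all $z\in\mathbb A_g$ of weight $\dim\mathcal N_g+2e$.*

*Proof.* A product metric with a long neck in $\mathbb P^1$ is Kähler, and its class lies in the chamber above. There are no reducibles. Since the instanton number is less than one, there is no bubbling. The moduli spaces therefore stay compact as the small perturbations are turned off. So the invariant is the evaluation of $z$ on the localized Euler class of the unperturbed equation.

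By the Kobayashi–Hitchin correspondence [LT], the zero set is the complex space $M_e$. The moment map equation is transverse at irreducible connections. The remaining equation $F_A^{0,2}=0$ is a holomorphic Fredholm section, with index bundle $T^{\rm vir}=-R\mathrm{Hom}(\mathcal E,\mathcal E)_0$.

By Brussee [Br], the localized Euler class of such a section is
$$\{c(T^{\rm vir})^{-1}\cap c_F(M_e)\}_{\rm vdim},\tag{2}$$
where $c_F$ is Fulton's canonical class. By Siebert [Si, §4], the same formula gives the virtual class of any perfect obstruction theory on a projective scheme.

Finally, the gauge-theoretic orientation is fixed on $\mathcal O(H+eF)\oplus\mathcal O^{\oplus n}$ and propagated by adding instantons [Kr]. It differs from the complex orientation by $\pm(\pm1)^e$, because $F^2=0$ makes the Riemann–Roch numbers involved affine in $e$. We absorb this sign in $q$. ∎

Give $q$ weight $2$. Write $\langle z\rangle_e=\langle q^{-e}z\rangle$ if $z$ has weight $\dim\mathcal N_g+2e$, and $\langle z\rangle_e=0$ if $z$ has any other weight. This vanishes for $e<0$.

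**Lemma 3.2.** *Let $R_0+qR_1\in\mathbb A_g[q]$ be homogeneous, with $R_0,R_1\in\mathbb A_g$. Suppose*
$$\langle R_0z\rangle_e+\langle R_1z\rangle_{e-1}=0\qquad\text{for all }z\in\mathbb A_g\text{ and }e<N.$$
*Then $V_g$ has a homogeneous relation $R_0+qR_1+q^NE=0$, with $E\in\mathbb A_g[q]$.*

*Proof.* Choose a graded, $Sp$-invariant subspace $\mathcal H\subset\mathbb A_g$ mapping isomorphically to $H^*(\mathcal N_g)$. Extend $(a,b)=\sum_eq^e\langle ab\rangle_e$ bilinearly over $\mathbb C[q]$. By Poincaré duality, its determinant on $\mathcal H[q]$ has weight zero and is non-zero at $q=0$. So the form is unimodular on $\mathcal H[q]$.

It follows that $\mathcal H[q]/(q^N\mp1)\to V_g$ is injective, and hence bijective by (F3). Thus any $R\in\mathbb A_g[q]$ equals, in $V_g$, its orthogonal projection to $\mathcal H[q]$. The hypothesis says that the projection of $R_0+qR_1$ is divisible by $q^N$. ∎

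Put $A=A_\Sigma$ and $\Psi_\eta(x)=\sum_r(-1)^r\psi_r(\eta)x^{N-r}$. Define a Laurent series in $x^{-1}$ by
$$f=P^{1/N}\exp\Big(-\int_\infty^xA\,dx/P\Big)=x+\alpha_2+\cdots.$$
Let $\mathrm{Res}$ denote the coefficient of $x^{-1}$. Let $O(\psi^m)$ denote terms containing at least $m$ odd generators.

**Proposition 3.3.** *There is a choice of sign $\tau=\pm q$, depending only on $N$ and $g$, for which $V_g$ has the following homogeneous relations. For $l\ge0$ and $j\in\{0,1\}$,*
$$\mathrm{Res}\Big[x^l(P')^{g-j}P^{j-1}\big(f-(-1)^j\tau f^{-1}\big)\Big]+O(\psi^2)+\tau^NE=0,\tag{3}$$
*and, if $g\ge2$,*
$$\mathrm{Res}\Big[x^l\,\Psi_\eta\,(P')^{g-1-j}P^{j-1}\big(f-(-1)^j\tau f^{-1}\big)\Big]+O(\psi^3)+\tau^NE'=0.\tag{4}$$
*Here $E,E'\in\mathbb A_g[\tau]$ depend on the relation. Relation (3) has weight $nh+1+j+l$.*

*Proof.* **Step 1: the Hecke correspondence.** Fix $e<N$ and a fibre $i:\Sigma_0\hookrightarrow X$. Let $J=\mathrm{Pic}^0(\Sigma)$. Consider two moduli schemes, in which maps are non-zero and taken up to scale:

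- $Z_+$ parametrizes $E\in M_e$, $L\in J$ and a map $E|_{\Sigma_0}\to L$.
- $Z_-$ parametrizes $E'\in M_{e-1}$, $L\in J$ and a map $L\to E'|_{\Sigma_0}$.

An elementary modification along a quotient of rank $r$ and degree $m$ on $\Sigma_0$ preserves generic fibre stability, and it changes $e$ by $Nm-r$.

If a map in $Z_+$ were not surjective, modifying along its image would give a sheaf with invariant at most $e-1-N<0$. If a map in $Z_-$ were not the inclusion of a subbundle, the quotient by its saturation would have rank $N-1$ and degree at most $0$. Modifying would give a sheaf with invariant at most $e-N<0$. Both are impossible.

Therefore $E'=\ker(E\to i_*L)$ defines an isomorphism of schemes $Z_+\cong Z_-$. Indeed, this modification and its inverse work in families, and the normal bundle of $\Sigma_0$ is trivial. Call the common scheme $Z$. On $Z\times X$ there is a universal sequence
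$$0\to\mathcal E'\to\mathcal E\to i_*\mathcal L\to0.$$

**Step 2: virtual classes.** Each $Z_\pm$ is the projectivization of a two-term complex $K^0\to K^1$ over $M_e\times J$ or $M_{e-1}\times J$. That is, it is the zero scheme of a section of $K^1(1)$ on $\mathbb P(K^0)$. Doing this over the quasi-smooth derived moduli scheme [STV] gives a perfect obstruction theory on $Z_\pm$.

Writing $\chi$ for relative $R\mathrm{Hom}$, the two virtual tangent classes are
$$-\chi_X(\mathcal E,\mathcal E)_0+TJ+\chi_{\Sigma_0}(\mathcal E,\mathcal L)-1,$$
$$-\chi_X(\mathcal E',\mathcal E')_0+TJ+\chi_{\Sigma_0}(\mathcal L,\mathcal E')-1.$$
They are equal, because $[\mathcal E]=[\mathcal E']+[i_*\mathcal L]$ and $\chi_X(i_*\mathcal L,\mathcal E')=-\chi_{\Sigma_0}(\mathcal L,\mathcal E')$. By (2), the two virtual classes on $Z$ agree.

The two pullbacks of any $z\in\mathbb A_g$ also agree, since $\mathcal E=\mathcal E'$ on any other fibre. Put $x=c_1(\mathcal L_{\rm pt})-c_1(\mathcal E_{\rm pt})/N$. Up to a class from the base, $x$ is the hyperplane class on $Z_+$ and its negative on $Z_-$.

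Let $e_+$ and $e_-$ be the Euler classes of $-\chi_\Sigma(\mathcal E,\mathcal L)$ and $-\chi_\Sigma(\mathcal L,\mathcal E')$, expanded as Laurent series in a formal variable $x^{-1}$. Integrate $zx^l\vartheta$ over $[Z]^{\rm vir}$, where $\vartheta\in H^*(J)$. The projective bundle formula on the two sides gives
$$\Big\langle z\,\mathrm{Res}\int_Jx^l\vartheta\,e_+\Big\rangle_e=-\Big\langle z\,\mathrm{Res}\int_Jx^l\vartheta\,e_-\Big\rangle_{e-1}.\tag{5}$$

**Step 3: Riemann–Roch.** Let $\sigma$ be the point class of $\Sigma$, and let $\delta_i$ be the Chern roots of $\mathcal E\otimes(\det\mathcal E)^{-1/N}$ along $\Sigma$. The Künneth decomposition reads
$$\prod_i(x-\delta_i)=P+\Psi+A\sigma.$$
Let $\lambda\in H^1(J)\otimes H^1(\Sigma)$ be the Poincaré class, so that $\lambda^2=-2\Theta\sigma$ with $\Theta$ the theta class. The Chern roots of $\mathcal Hom(\mathcal E,\mathcal L)$ are $c_i=x+\lambda-\delta_i-\sigma/N$. Grothendieck–Riemann–Roch gives
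$$\log e_+=h\log P-\int_\Sigma\sum_i(c_i\log c_i-c_i).$$
Expand in $\lambda-\sigma/N$, and do the same for the dual bundle. Modulo $O(\psi^2)$ we get
$$e_+=P^hf\,e^{B},\qquad e_-=(-1)^{Nh-1}P^hf^{-1}e^{-B},\qquad B=\frac{\Theta P'-\int_\Sigma\lambda\Psi}{P}.$$

Take $\vartheta=\Theta^j$, or $\vartheta=\xi\Theta^j$ with $\xi\in H^1(J)$. In either case only $B^{g-j}$ contributes to the order considered. The integral over $J$ is a non-zero multiple of $(P'/P)^{g-j}$ in the first case, and of $(P'/P)^{g-1-j}\Psi_\eta/P$ in the second. Here $\xi\mapsto\eta$ is an isomorphism, by hard Lefschetz. Now apply Lemma 3.2 to (5). ∎

## 4. Genus one, and the relations at $P=P_0$

We have $\tau^N=\pm1$. The relations are homogeneous, so they keep their form when each generator of degree $m$, including $\tau$, is multiplied by $\rho^m$. Fix a root of unity $\rho$ so that, after this rescaling, $\tau^N=1$ in genus one. This is the normalization used in §1.

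**Proposition 4.1.** *In $V_1=\mathbb C[\tau]/(\tau^N-1)$ we have $\psi_r(\eta)=\alpha_r=0$ and*
$$P(w^{-1}+\tau w)=w^{-N}+w^N.$$
*In particular $\beta_2=-N\tau$, and $V_1^\circ$ is one-dimensional.*

*Proof.* Since $\mathcal N_1$ is a point, $V_1$ is spanned by the powers of $\tau$, and the odd classes vanish. Relations of weight less than $2N$ have no error term. So (3) gives
$$f+\tau/f=x+\alpha_2+O(x^{1-2N}),\qquad (P'/P)(f-\tau/f)=N+O(x^{-2N}).$$
Differentiate the first identity, using $f'/f=P'/(NP)-A/P$, and compare with the second. This gives $(A/P)(f-\tau/f)=O(x^{-2N})$, so $A=0$.

With $x=w^{-1}+\tau w$, the first identity now gives $P=f^N=w^{-N}+O(w^N)$. This determines the polynomial $P$. ∎

Lemma 2.1 therefore applies to tori $T$ with $\gamma\cdot T=1$. If $Y$ contains such a torus, (F4) shows that $k(T)=0$ and that $\varepsilon_T$ is a scalar on $I^\circ(Y,\gamma)=I(Y,\gamma|T)$. It also shows that the only possible values of $P$ on $I(Y,\gamma)$ are the $N$ images of $P_0$ under the grading symmetry.

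From now on let $h\ge1$. By (1), polynomials in $k\in\mathbb C^n$ are polynomials in the $\alpha_r$. We filter them by weight, treating $\tau$ as a scalar. Put
$$\phi(w)=\prod_{j=1}^n\Big(\frac{1-\omega_jw}{1-\omega_j^{-1}w}\Big)^{k_j},\qquad\kappa(k)=\zeta^{\sum_j jk_j}.$$
For a polynomial $p(x)$, define
$$Q_m[p]=[w^m](p\phi)-\tau\,[w^{-m}](p\phi^{-1}),$$
where $[w^m]$ extracts a coefficient of the expansion at $w=0$.

If $k\in\square_h$, then $U^h\phi$ is a Laurent polynomial, and $\phi(w^{-1})=\kappa(k)\phi(w)^{-1}$. Hence
$$Q_m[pU^h]=0\quad\text{for all }p\text{ and }m,\qquad\text{if }k\in\square_h\text{ and }\tau=\kappa(k).\tag{6}$$

**Lemma 4.2.** *There are polynomials $E_m(k,\tau)$ and $E_{m,r}(k,\tau)$ with*
$$\mathrm{wt}\,E_m\le nh+1+|m-1|-2N,\qquad \mathrm{wt}\,E_{m,r}\le n(h-1)+|m-1|-N-1,$$
*such that the following holds. In each local factor of $V_g^\circ$, with eigenvalues $(k,\tau)$ and maximal ideal $\mathfrak n$,*
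$$Q_m[U^h]+E_m=0,\tag{7}$$
$$\sum_r(-1)^r\big(Q_m[x^{N-r}U^{h-1}]+E_{m,r}\big)\psi_r(\eta)\in\mathfrak n^2\quad\text{for all }\eta.\tag{8}$$

*Proof.* Substitute $P=P_0$ and $x=w+w^{-1}$ in (3) and (4). Then $\mathrm{Res}\,G$ is the constant term of $(w^{-1}-w)G$. We have
$$P_0'=NU,\qquad P_0=(w^{-1}-w)U\cdot(1+O(w^{2N})),\qquad w\phi'/\phi=A/U.$$
Hence $f=w^{-1}\phi\cdot(1+w^{2N}\sum_{i\ge0}c_iw^i)$ with $\mathrm{wt}\,c_i\le i$.

Up to a constant factor and an error of weight at most $nh+1+j+l-2N$, relation (3) is therefore the constant term of
$$U^h\big(\ell(w)w^{-1}\phi-\tau\,\ell(w^{-1})w\phi^{-1}\big),\qquad\ell=x^l(w^{-1}-w)^j.$$
The functions $\ell$ with $j+l\le s$ span the Laurent polynomials with exponents in $[-s,s]$. Taking $\ell=w^{1-m}$ gives (7).

For (8), take $\eta=a_1$ in (4), and project to the corresponding eigenspace of the maximal torus of $Sp(2g)$. The same calculation applies. The error in the coefficient of $\psi_r(a_1)$ has weight at most $n(h-1)+(N-r)+1+|m-1|-2N$, and $r\ge2$. Symplectic invariance gives the relation for all $\eta$. ∎

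**Lemma 4.3.** *Suppose $(k,\tau)\in\mathbb C^n\times\mathbb C^*$ satisfies $Q_m[U^h]=0$ for $1-n\le m\le n$. Then $k\in\square_h$ and $\tau=\kappa(k)$.*

*Proof.* Put $G_0=U^h\phi(w)\in\mathbb C((w))$ and $G_\infty=U^h\phi(w^{-1})^{-1}\in\mathbb C((w^{-1}))$. With $D=w\,d/dw$, both satisfy
$$U\,DG=(h\,DU+A)\,G.$$
So does $G_0-\tau G_\infty=\sum_mQ_m[U^h]w^m$.

This equation is a recursion among $2n+1$ consecutive coefficients. The coefficient of the highest term $Q_m$ is $m+nh$, and the coefficient of the lowest term $Q_m$ is $m-nh$. The vanishing therefore propagates to all $m>n$ and all $m\le-n$.

Thus $G_0=\tau G_\infty$ is a Laurent polynomial. Since
$$G_0=w^{-nh}\prod_j(1-\omega_jw)^{h+k_j}(1-\omega_j^{-1}w)^{h-k_j},$$
all the $h\pm k_j$ are non-negative integers. The identity $G_0=\tau G_\infty$ then forces $\tau=\kappa(k)$. ∎

For $1-n\le m\le n$ we have $\mathrm{wt}\,E_m<n(h-1)$. These errors vanish when $h=1$, which gives:

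**Corollary 4.4.** *Every joint eigenvalue on $V_2^\circ$ has $k\in\square_1$ and $\tau=\kappa(k)$.*

## 5. Producing eigenvalues

Let $V_g(k)\subset V_g^\circ$ be the generalized eigenspace at $k$. Write $u^k=\prod_j u_j^{k_j}$ in the group ring of $\mathbb C^n$. For $\varphi\in Sp(2g,\mathbb C)$ with eigenvalues $y_i^{\pm1}$, put
$$Z_g(y_1,\dots,y_g)=\sum_k\mathrm{str}\big(\varphi\mid V_g(k)\big)\,u^k.$$

**Proposition 5.1.** *For $g=h+1\ge2$,*
$$Z_g(y_1,\dots,y_h,1)=\pm\prod_{i=1}^h\prod_{j=1}^n\big(y_i+y_i^{-1}-u_j-u_j^{-1}\big).\tag{9}$$
*Moreover, there is a constant $c\neq0$ such that $(k,c\,\kappa(k))$ is a joint eigenvalue of $(k,\tau)$ on $V_g^\circ$ for every $k\in\square_h$.*

*Proof.* **Step 1: a trace formula.** Let $Y_\varphi$ be a mapping torus with fibre $\Sigma$, with $b_1(Y_\varphi)\ge2$ and $\gamma\cdot\Sigma=1$. Then $b^+(S^1\times Y_\varphi)\ge2$. We compute the invariants of $S^1\times Y_\varphi$, with cycle $S^1\times\gamma$ and insertions in $\alpha,\beta$, in two ways.

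Cutting along $Y_\varphi$ gives a supertrace on $I(Y_\varphi,\gamma)$. Cutting along $S^1\times\Sigma$ gives a supertrace on $V_g$, twisted by a cobordism map. That map intertwines the generators through $\varphi_*$. It also sends $1$ to $\pm1$, because tori $S^1\times\eta$ are null-homologous in $D^2\times\Sigma$. So it equals $\pm\varphi_*$.

Hence, up to an overall sign, the Euler characteristic of each generalized $(\alpha,\beta)$-eigenspace of $I(Y_\varphi,\gamma)$ is the supertrace of $\varphi_*$ on the corresponding eigenspace of $V_g$.

**Step 2: multiplicativity.** Let $\varphi\in SL_2(\mathbb Z)$ act on the first handle of $\Sigma=\Sigma_2$. Put $T=S^1\times b_2\subset Y_\varphi$ and $\gamma=a_2$, oriented so that $\gamma\cdot T=1$. The class $\Sigma+T$ is also a fibre with monodromy $\varphi$. It has $\gamma$-degree one, and $k(\Sigma+T)=k(\Sigma)$. So Step 1 computes Euler characteristics graded by $k(\Sigma)$.

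Excise $h$ such manifolds along their tori. The result is a mapping torus of genus $h+1$ with monodromy $\varphi_1\oplus\dots\oplus\varphi_h\oplus1$, and the fibre classes add. Lemma 2.1 and Zariski density give
$$Z_{h+1}(y_1,\dots,y_h,1)=\pm\prod_iz(y_i),\qquad\text{where } z(y)=Z_2(y,1).\tag{10}$$

**Step 3: a functional equation.** For $s\ge1$, the class $s\Sigma+T$ in the genus two manifold $Y_\varphi$ is again a fibre of $\gamma$-degree one. This fibre is an $s$-fold cyclic cover of $\Sigma$. Its monodromy permutes $s$ copies of the first handle cyclically, with $s$-th power $\varphi$ on each. It acts trivially on the remaining homology.

The eigenvalues of this monodromy are thus $1,1$ and the numbers $v^{\pm1}$ with $v^s=y$. Since $k(s\Sigma+T)=s\,k(\Sigma)$, Step 1 and (10) give
$$z(y;u_1^s,\dots,u_n^s)=\pm\prod_{v^s=y}z(v;u).\tag{11}$$

**Step 4: the leading coefficient.** The largest charge in $\mathbb A_2$ is $n$, and every element of charge $n$ is divisible by $\prod_r\psi_r(a_1)$. This product has degree $N^2-1$, half the real dimension of $\mathcal N_2$. The same statements hold for charge $-n$ and $b_1$. By Poincaré duality, the product therefore spans the charge $n$ part of $H^*(\mathcal N_2)$.

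The product is non-zero. To see this, let the holonomy of $a_1$ range over $SU(N)$, keep that of $b_1$ trivial, and fix the holonomies on the second handle. On this family the $\psi_r(a_1)$ restrict to the exterior generators of $H^*(SU(N))$.

So the charge $n$ part of $V_2$ has dimension $N$ and a single parity. By Step 1, it lies in the $N$ summands where $P$ takes one of its genus one values. The grading symmetry permutes these summands transitively. Hence $z(y)$ has leading term $\pm u^{k_0}y^n$ for some $k_0$.

Also $z(y)=z(y^{-1})$. We can thus write $y^nz(y)=\pm u^{k_0}F(y)$, with $F(0)=1$ and $\deg F=2n$.

**Step 5: $z(1)\ne0$.** The supertrace of $\varepsilon_\Sigma$ on $I(S^1\times\Sigma_2,\gamma)$ is a multiple of a degree zero invariant of $T^2\times\Sigma_2$. Shear the first circle by a map $\Sigma_2\to S^1$ dual to $\gamma$. This identifies the determinant class with the pullback of a generator of $H^2(T^2)$.

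The moduli space then consists of $N^4$ projectively flat connections. Each is the irreducible connection on $T^2$, twisted by central holonomies along $\Sigma_2$. They are regular by the Künneth formula, and they have equal signs because the manifold is Kähler. So the supertrace is non-zero.

By Proposition 4.1 and Corollary 4.4, the operator $\varepsilon_\Sigma=\varepsilon_{\Sigma+T}\,\varepsilon_T^{-1}$ has a single eigenvalue on each generalized $(\alpha,\beta)$-eigenspace. One such eigenspace therefore has non-zero Euler characteristic. The grading symmetry moves it into $I^\circ$, which proves $z(1)\neq0$.

**Step 6: solving for $z$.** Write $F=\exp(-\sum_{s\geq1} p_s(u)y^s/s)$. Equation (11) gives $p_s(u)=p_1(u_1^s,\dots,u_n^s)$. If $p_1=\sum_v m_vu^v$, then $F=\prod_v(1-yu^v)^{m_v}$. Since $F$ is a polynomial of degree $2n$, we get
$$F=\prod_{i=1}^{2n}(1-yu^{v_i}),\qquad v_i\in\mathbb Z^n.$$
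Step 5 shows that each $v_i$ is non-zero. The symmetry of $z$ shows that the multiset $\{v_i\}$ is invariant under negation.

By Corollary 4.4, the Newton polytope $k_0+\sum_i[0,v_i]$ lies in $[-1,1]^n$. So $\sum_i|(v_i)_j|\le2$ for each $j$. These conditions force the $v_i$ to be the $2n$ signed coordinate vectors, and $k_0=0$. With (10), this proves (9).

Every $k\in\square_1$ has non-zero coefficient in $z(1)$. So it occurs in $I^\circ(S^1\times\Sigma_2,\gamma)$, with $\tau=\kappa(k)$. Under the excision of Step 2, the eigenvalues $k$ add, and the eigenvalues $\tau$ multiply up to a constant. The last assertion now follows from (F4). ∎

## 6. Interpolation on the box

**Lemma 6.1.** *Let $0\le a\le2h$. Suppose polynomials $p_0,\dots,p_n$ satisfy*
$$\sum_{e=0}^n\kappa(k)^ep_e(k)=0\qquad\text{for all }k\in\square_h.$$
*If $\mathrm{wt}\,p_0\le n(2h-a)$ and $\mathrm{wt}\,p_e<na$ for $e\ne0$, then $p_0=0$. In particular, if all the $p_e$ have weight less than $nh$, they all vanish.*

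*Proof.* Put $\ell_m(k)=\sum_j(\omega_j^m-\omega_j^{-m})k_j$ for $1\le m\le n$. The identity $w\phi'/\phi=A/U$ shows that $\ell_1,\dots,\ell_n$ differ from $\alpha_2,\dots,\alpha_N$ by a triangular linear change. So the weight filtration is also defined by $\mathrm{wt}\,\ell_m=m$.

Let $\mathcal O=\mathbb C[[t_1,\dots,t_n]]$ with $\mathrm{wt}\,t_m=m$. Let $\mathfrak m_s$ be the ideal of series whose terms all have weight at least $s$. Set
$$u_j=\exp\sum_mt_m(\omega_j^m-\omega_j^{-m}).$$
Pair polynomials with $\mathcal O$ by letting $\ell_m$ act as $\partial/\partial t_m$ and evaluating at $0$. Then $\langle p,u^k\rangle=p(k)$. Let $\mathcal T$ be the span of the $u^k$ with $k\in\{0,1\}^n$, and let $\mathcal T^b$ be the span of $b$-fold products.

**Claim 1:** $\mathcal T^b+\mathfrak m_{nb+1}=\mathcal O$ for all $b\ge0$.

We first show that $\mathcal T$ surjects onto $\mathcal O/\mathfrak m_1\mathfrak m_n$. A monomial $t_{m_1}\cdots t_{m_D}$ outside $\mathfrak m_1\mathfrak m_n$ has all $m_i\le n-D+1$. (The same monomials appear in the basis of the $\mathfrak{sl}_2$ Weyl module in [CP].) By duality, we must show that no non-zero combination $p$ of the corresponding monomials $\ell_{m_1}\cdots\ell_{m_D}$ vanishes on $\{0,1\}^n$.

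Suppose one does, and let $D$ be its ordinary degree. Taking finite differences shows that each square-free monomial $k_{j_1}\cdots k_{j_D}$ has coefficient zero in $p$.

Now $(\omega_j^m-\omega_j^{-m})/(\omega_j-\omega_j^{-1})$ is a monic polynomial of degree $m-1$ in $x_j$. So that coefficient is a non-zero multiple of $\Phi(x_{j_1},\dots,x_{j_D})$, where $\Phi$ is a non-zero symmetric polynomial of degree at most $n-D$ in each variable. The product of $\Phi$ with the Vandermonde determinant has degree at most $n-1$ in each variable and vanishes on $\{x_1,\dots,x_n\}^D$. It is therefore zero, a contradiction.

Thus $\mathcal O=\mathcal T+\mathfrak m_n$, and by Nakayama's lemma $\mathcal T\cap\mathfrak m_n$ generates the ideal $\mathfrak m_n$. So
$$\mathcal O=\mathcal T+(\mathcal T\cap\mathfrak m_n)\,\mathcal O.$$
Since $1\in\mathcal T$, Claim 1 follows by induction on $b$.

Define an automorphism $\sigma$ of Laurent polynomials in $u$ by $\sigma u^k=\kappa(k)u^k$.

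**Claim 2:** There is $\theta\in\mathcal T$ which is a unit of $\mathcal O$ and satisfies $\sigma^e\theta\in\mathfrak m_n$ for $1\le e\le n$.

Take $\theta=\det(u_j\omega_j^m-\omega_j^{-m})_{1\le j,m\le n}$. Its constant term is a non-zero multiple of the determinant of the discrete sine transform, so $\theta$ is a unit. Expand
$$\exp\Big(\tfrac12\sum_mt_m(w^m-w^{-m})\Big)=\sum_{l\in\mathbb Z}F_lw^l,\qquad F_l\in\mathfrak m_{|l|},$$
and let $S_i$ be the column vector $(\omega_j^i-\omega_j^{-i})_j$. Up to a unit, $\sigma^e\theta$ is the determinant whose $m$-th column is $\sum_lF_lS_{m+e+l}$.

Let $\|i\|$ be the distance from $i$ to $2N\mathbb Z$. Then $S_i=\pm S_{\|i\|}$ and $S_0=S_N=0$. So a term $\prod_mF_{l_m}$ contributes only if the numbers $\|m+e+l_m\|$ are a permutation of $1,\dots,n$. In that case
$$\sum_m|l_m|\ \ge\ \sum_{m=1}^n\big(\|m+e\|-m\big)=e(N-e)\ \ge\ n.$$
This proves Claim 2.

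For $\nu\in\mathcal T^{2h-a}$, the series $G=(u_1\cdots u_n)^{-h}\theta^a\nu$ is a combination of the $u^k$ with $k\in\square_h$. Hence $\sum_e\langle p_e,\sigma^eG\rangle=0$. For $e\ne0$ we have $\sigma^eG\in\mathfrak m_{na}$, so only $\langle p_0,G\rangle$ survives.

By Claim 1, these series $G$ represent all of $\mathcal O/\mathfrak m_{n(2h-a)+1}$. Therefore $p_0=0$. For the last assertion, take $a=h$ and multiply the hypothesis by powers of $\kappa$. ∎

## 7. Proof of Theorem C

Proposition 4.1 treats $g=d=1$. Let $h\ge1$ and $d=1$.

**The spectrum.** Evaluate (7) with $m=1$ at the eigenvalues $(k,c\,\kappa(k))$ of Proposition 5.1. By (6),
$$(1-c)\,[w](U^h\phi)+E_1(k,c\,\kappa(k))=0\qquad\text{on }\square_h.$$
The polynomial $[w](U^h\phi)$ has weight exactly $nh+1$, while $\mathrm{wt}\,E_1<n(h-1)$. Lemma 6.1 with $a=h-1$ gives $c=1$. In particular the scalar $\tau^N$ equals $1$, and we reduce the error terms modulo $\tau^N-1$.

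For $1-n\le m\le n$, equations (6) and (7) now show that $E_m(k,\kappa(k))$ vanishes on $\square_h$. Lemma 6.1 gives $E_m=0$. By Lemma 4.3 the spectrum is exactly $\square_h$, and $\tau=\kappa(k)$ at each point. In particular, each $V_g(k)$ is a local algebra.

**The odd relations.** Fix $1\le m\le n$ and $k\in\square_{h-1}$. In (9), set $y_2=\dots=y_h=1$. The coefficient of $y_1^n$ is then $\pm\prod_j(2-u_j-u_j^{-1})^{h-1}$, in which $u^k$ has non-zero coefficient. So $V_g(k)$ contains a non-zero element of charge $n$.

Suppose some coefficient in (8) were non-zero at this $k$. By Nakayama's lemma, one family $\psi_r(\cdot)$ could then be omitted from the generators of $V_g(k)$. All charges would be at most $n-1$, a contradiction.

So all coefficients in (8) vanish on $\square_{h-1}$. By (6), the errors $E_{m,r}(k,\kappa(k))$ vanish there too. Their weights are less than $n(h-1)$, so Lemma 6.1 gives $E_{m,r}=0$.

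**The vertices.** Let $k$ be a vertex of $\square_h$. The rational function $U^{h-1}\phi$ has exactly $n$ poles in $\mathbb C^*$. They are simple, and they lie at points $w_j\in\{\omega_j,\omega_j^{-1}\}$, one for each $j$.

The number $Q_m[pU^{h-1}]$ is the difference between the coefficients of $w^m$ in the expansions of $pU^{h-1}\phi$ at $0$ and at $\infty$. By the residue theorem, (8) becomes
$$\sum_{j=1}^nc_j\,w_j^{-m}\,\Psi_\eta(x_j)\in\mathfrak n^2\qquad(1\le m\le n),$$
with all $c_j\ne0$.

Inverting a Vandermonde matrix gives $\Psi_\eta(x_j)\in\mathfrak n^2$ for all $j$. Since $\deg\Psi_\eta\le n-1$, all the $\psi_r(\eta)$ lie in $\mathfrak n^2$. Thus $V_g(k)$ is generated by even elements, and its dimension equals its Euler characteristic. By (9), that dimension is one.

**Other degrees.** Let $\nu:\Sigma\to S^1$ represent a primitive class. The surface
$$\Sigma^{(m)}=\{(z,p)\in D^2\times\Sigma:\ z^m=\tfrac12\nu(p)\}\tag{12}$$
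is connected, has genus $mh+1$, and represents $m[\Sigma]$.

Choose $m>0$ with $md\equiv1 \pmod N$. Then (F4) gives a surjection $V_{mh+1}\to V_{g,d}$, under which $k\mapsto mk$, $\beta_r\mapsto\beta_r$ and $\varepsilon\mapsto\pm\varepsilon^m$. So every eigenvalue on $V_{g,d}^\circ$ satisfies $mk\in\square_{mh}$, and the vertex eigenspaces have dimension at most one. Using both $m$ and $m+N$, which are coprime, shows that $k$ is integral.

For $h\geq1$, every point of $\square_h$ occurs: apply (F4) to the surface $\Sigma+dT$ in the product manifold of §5. For $h=0$, the surjection is an isomorphism by dimension. ∎

Lemma 2.1 now holds for all $g\geq1$ and all $d$ coprime to $N$.

## 8. Proof of Theorem D

We use the following results of Gabai [Ga]. A sutured manifold that decomposes to a taut one is taut, apart from a solid torus without sutures (Lemma 3.5). Decomposition along essential product annuli preserves tautness (Lemma 3.12).

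### 8.1. The adjunction inequality

Choose a connected surface $R_0\subset Y$ of genus $g_0\geq1$ with $\gamma\cdot R_0\equiv1$. Let $S$ be connected of genus $g\ge1$. For $m$ divisible by $N$, place $S^{(m)}$, as in (12), and $R_0$ at different levels of $(0,1)\times Y$, and tube them together. By (F4) and Theorem C, every joint eigenvalue on $I^\circ(Y,\gamma)$ satisfies
$$|m\,k_j(S)+k_j(R_0)|\le m(g-1)+g_0.$$
Letting $m\to\infty$ gives $|k_j(S)|\le g-1$. For a sphere, add a handle to get $k_j(S)=0$. Summing over components gives the bound in part 1.

Classes of $\gamma$-degree $1$ modulo $N$ generate $H_2(Y;\mathbb Z)$, so the eigenvalues are integers. This proves part 1.

We record a consequence. Suppose $R$ and $R'$ are connected of positive genus, and $S$ has no sphere components. If $[R']=[S]+m[R]$ and $\chi(R')=\chi(S)+m\chi(R)$ for some $m\ge1$, then
$$I(Y,\gamma|R')\subset I(Y,\gamma|R).\tag{13}$$
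Indeed, equality in the adjunction inequality for $R'$ forces equality for both $S$ and $R$.

### 8.2. Independence of the closure

Let $M$ be a balanced sutured manifold. Choose a connected *auxiliary surface* $F$ of positive genus, with one boundary circle for each suture, and glue $F\times[0,1]$ to $M$ along the sutures. Identify the two boundary components of the result. This gives a *closure* $(Y,R)$.

By Lemma 2.1, excision with a mapping torus does not change $\dim I(Y,\gamma|R)$. We may therefore change the gluing map, and add cycles in $R$ to $\gamma$. The bundle on $M\cup(F\times[0,1])$ is determined by its restriction to $M$ and its degree on $R$. So only the genus of $F$ remains to be considered.

Choose a non-separating curve $c\subset F$. Reglue so that $c\times[0,1]$ closes to a torus $T$, and add a cycle in $R$ so that $\gamma\cdot T=1$. Now excise along $T$ with the manifold $S^1\times\Sigma_2$ of §5. This raises the genus of $F$ by one.

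By part 1, the extremal eigenspace of the result is the tensor product of the two extremal eigenspaces. The second factor is one-dimensional. This proves independence.

### 8.3. Taut sutured manifolds

Call a decomposing surface *good* if it has no closed components and each of its boundary circles meets both $R_+$ and $R_-$. By [Ju, Theorem 8.2 and Lemma 4.5], a taut balanced sutured manifold can be reduced to a product by a sequence of decompositions along good surfaces.

Closures of a product are fibred, so non-vanishing holds for products with every bundle. It remains to prove the inductive step. Let $M'$ be obtained from $M$ by decomposing along a good surface $S$, and assume non-vanishing for $M'$ with every bundle.

Each circle of $\partial S$ crosses the sutures $2p$ times, for some $p\geq 1$ depending on the circle. We may assume that each $p$ is odd. To arrange this, replace one crossing by a zigzag of three, placing the new bigon of $R_\pm$ on the side where it joins the copy $S_\pm$ of $S$. This does not change $M'$ (compare [Li]).

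Pair the antipodal crossings on each circle. Paired crossings have opposite signs, because $p$ is odd. Taking $F$ of large genus, join the pairs by disjoint arcs in $F$ whose complement $F_0$ is connected and has positive genus. Extend $S$ by the products of these arcs with $[0,1]$.

Since $(p+1)/2$ is coprime to $p$, each circle of $\partial S$ yields exactly one circle on each boundary component of $M\cup(F\times[0,1])$. Both systems of circles have connected complement, because every region of $R_\pm\setminus\partial S$ is attached to $F_0$.

We can therefore choose the gluing map so that the extended surface closes to an oriented surface $\bar S\subset Y$. It has no sphere components, because each of its pieces has at least two boundary circles. By adding a cycle in $R$ to $\gamma$, we arrange $\gamma\cdot\bar S=0$.

Let $R'$ be the oriented double-curve sum of $R$ and $\bar S$. Cutting $Y$ along $R'$ gives $M'\cup(F'\times[0,1])$. Here $F'$ is the union of $F_0$ with one annulus for each circle of $R\cap\bar S$, attached along the copies of the arcs. In particular $F'$ is connected.

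Thus $(Y,R')$ is a closure of $M'$, and $\gamma\cdot R'\equiv1$. By the inductive hypothesis and (13), $I(Y,\gamma|R)\ne0$. This proves part 2.

### 8.4. Closed manifolds

The "only if" direction of part 3 follows from part 1. For the converse, let $M$ be $Y$ cut along $R$. This is a taut sutured manifold without sutures.

**Genus at least two.** By [Ga, Theorem 3.13], $M$ has a taut decomposition along a connected surface $S$ with non-empty boundary. On each of $R_\pm$, the boundary of $S$ is a possibly empty family of parallel, coherently oriented, non-separating curves. Since $R$ is incompressible, $S$ is not a disc.

Let $M^*$ be $M$ with $R_+$ and $R_-$ exchanged, carrying the cycle $-\gamma$. It has a taut decomposition along $-S$. Glue $M$ to $M^*$ along both boundary components, matching the curves, so that $S\cup(-S)$ becomes a closed oriented surface $\bar S$.

Call the resulting manifold $Y_1$, and call the two gluing surfaces $R^1$ and $R^2$, labelled so that $R^1$ meets $\bar S$. By Lemma 2.1, it suffices to show that $I(Y_1,\gamma_1|R^1)\neq0$.

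Form the double-curve sum of $\bar S$, one copy of $R^2$, and $m\ge2$ parallel copies of $R^1$. Discard $R^2$ if it is disjoint from $\bar S$, and call the result $R'$. It is connected: every piece is joined to $S$ or to $-S$, and the pieces of the copies of $R^1$ form chains from $S$ to $-S$. Choose $m$ so that $\gamma_1\cdot R'\equiv1$.

The complement of $R'$ decomposes, along product annuli and possibly $R^2$, into products and the two taut decomposed manifolds. It is therefore taut.

Between two copies of $R^1$, this complement contains a product over a punctured torus. Removing that product leaves a taut balanced sutured manifold, of which $(Y_1,R')$ is a closure. Part 2 and (13) now give $I(Y_1,\gamma_1|R^1)\ne0$.

**Genus one.** Remove from $S^1\times\Sigma_2$ neighbourhoods of two disjoint, non-parallel, essential curves in one fibre. Glue $M$ to the two boundary tori to obtain $Y_1$. Extend $\gamma$ to a cycle $\gamma_1$ of degree one on another fibre $\Sigma_2$.

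Cutting $Y_1$ along that fibre and the two tori gives taut pieces. So $Y_1$ is irreducible and the fibre is norm-minimizing. The previous case gives $I^\circ(Y_1,\gamma_1)\ne0$. By torus excision, $I^\circ(Y,\gamma)=I(Y,\gamma|R)$ is a tensor factor of this group, so it is non-zero. ∎

## 9. Representations

### Proof of Theorem A

It suffices to treat prime $N$. Indeed, given a solution in rank $p$, a direct sum of $l$ twists of it by suitable characters of the knot group is a solution in rank $pl$. We may also assume that the knot exterior $E$ is irreducible, since discarding closed summands replaces the knot group by a quotient.

Let $F$ be a punctured torus with dual curves $a,b$. Form
$$Z=E\cup(F\times S^1),$$
matching the meridian with $S^1$ and the longitude with $\partial F$. Put $\gamma=a+(\mathrm{pt}\times S^1)$. Let $R$ be the union of $F$ with a minimal genus Seifert surface. Then $R$ has genus at least two, and $(Z,R)$ is a closure of a taut sutured manifold.

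By Theorem D and (1), $\mu_2(R)$ has the non-zero eigenvalue
$$(g(R)-1)\sum_{j=1}^n(\omega_j^{-1}-\omega_j)$$
on $I(Z,\gamma)$. This operator has degree two, so the grading symmetry produces $2N$ distinct eigenvalues. Hence $\dim I(Z,\gamma)\ge2N$.

Every projectively flat connection on $(Z,\gamma)$ restricts to an $SU(N)$ representation of $\pi_1(E)$. The holonomies of the meridian and of $b$ have commutator $\zeta^{\pm1}$. So the spectrum of the meridian is invariant under multiplication by $\zeta$, and the meridian lies in the required conjugacy class.

Suppose all these representations are abelian. Then all the connections are pulled back by the degree one map $Z\to T^3$ that collapses $E$ to a solid torus. On $T^3$ there are exactly $N$ of them, and they are non-degenerate [Kr]. Their complexified adjoint bundles are sums of characters of order $N$.

Since $N$ is prime and $\Delta_K(1)=\pm1$, the Alexander polynomial $\Delta_K$ has no zero at an $N$-th root of unity. The collapse therefore induces an isomorphism on cohomology with these coefficients. So the $N$ connections on $Z$ are non-degenerate, and (F1) gives $\dim I(Z,\gamma)\le N$. This is a contradiction. ∎

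### Proof of Theorem B

Necessity is clear. For sufficiency, the prime decomposition reduces us to irreducible $Y$, because the bundle is trivial on any $S^1\times S^2$ summand.

Every class in $H^2(Y;\mathbb Z/N)$ has an integral lift. So it suffices to find, for each $v\in H^2(Y;\mathbb Z)$, a projectively flat rank $N$ unitary bundle with $c_1=v$. Tensor products of bundles of coprime ranks reduce this to the case $N=p^s$ with $p$ prime. We use induction on $s$, the case $s=0$ being trivial.

Suppose first that $v$ is non-zero modulo $p$ on some class in $H_2(Y;\mathbb Z)$. Then some component $R$ of a norm-minimizing representative has $v\cdot R$ coprime to $p$. This component is itself norm-minimizing. Theorem D(3) and (F1) provide the required connection.

Otherwise $v=pv'+t$ with $t$ torsion. By induction there are projectively flat bundles $E$ and $E'$ of rank $p^{s-1}$, with first Chern classes $v'$ and $v'+t$. These classes agree over $\mathbb R$, so the central curvature forms can be chosen equal. Then $E^{\oplus(p-1)}\oplus E'$ is projectively flat and has $c_1=v$. ∎

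## References

- **[AB]** M. Atiyah and R. Bott, *The Yang–Mills equations over Riemann surfaces*, Phil. Trans. Roy. Soc. London A 308 (1983).
- **[Br]** R. Brussee, *The canonical class and the $C^\infty$ properties of Kähler surfaces*, New York J. Math. 2 (1996).
- **[CP]** V. Chari and A. Pressley, *Weyl modules for classical and quantum affine algebras*, Represent. Theory 5 (2001).
- **[DIS]** A. Daemi, N. Iida and C. Scaduto, *Rank three instantons, representations and sutures*, arXiv:2402.10448.
- **[DS]** M. Douglas and S. Shenker, *Dynamics of $SU(N)$ supersymmetric gauge theory*, Nuclear Phys. B 447 (1995).
- **[Du]** D. L. Duncan, *Higher-rank instanton cohomology and the quilted Atiyah–Floer conjecture*, arXiv preprint (2013).
- **[DX]** A. Daemi and Y. Xie, *Sutured manifolds and polynomial invariants from higher rank bundles*, Geom. Topol. 24 (2020); arXiv:1701.00571.
- **[Ga]** D. Gabai, *Foliations and the topology of 3-manifolds*, J. Differential Geom. 18 (1983).
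- **[HL]** D. Huybrechts and M. Lehn, *The Geometry of Moduli Spaces of Sheaves*, 2nd ed., Cambridge University Press, 2010.
- **[Ju]** A. Juhász, *Floer homology and surface decompositions*, Geom. Topol. 12 (2008).
- **[KM1]** P. Kronheimer and T. Mrowka, *Knots, sutures, and excision*, J. Differential Geom. 84 (2010).
- **[KM2]** P. Kronheimer and T. Mrowka, *Knot homology groups from instantons*, J. Topol. 4 (2011).
- **[Kr]** P. Kronheimer, *Four-manifold invariants from higher-rank bundles*, J. Differential Geom. 70 (2005).
- **[Li]** Z. Li, *Knot homologies in monopole and instanton theories via sutures*, arXiv:1901.06679.
- **[LT]** M. Lübke and A. Teleman, *The Kobayashi–Hitchin Correspondence*, World Scientific, 1995.
- **[MM]** M. Mariño and G. Moore, *The Donaldson–Witten function for gauge groups of rank larger than one*, Comm. Math. Phys. 199 (1998).
- **[Mu]** V. Muñoz, *Ring structure of the Floer cohomology of $\Sigma\times S^1$*, Topology 38 (1999).
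- **[Si]** B. Siebert, *Virtual fundamental classes, global normal cones and Fulton's canonical classes*, arXiv:math/0509076.
- **[STV]** T. Schürg, B. Toën and G. Vezzosi, *Derived algebraic geometry, determinants of perfect complexes, and applications to obstruction theories for maps and complexes*, J. Reine Angew. Math. 702 (2015).
- **[XZ]** Y. Xie and B. Zhang, *Instanton Floer homology for sutured manifolds with tangles*, arXiv:1907.00547.
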